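\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator\vol{vol}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\age{age}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\d{\mathrm{d}}
\def\ddc{\mathrm{dd}^c}
\def\wk{\rightharpoonup}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Eigenforms and the McKay correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We find the limit of the whole spectrum of the Hodge Laplacian as Ricci-flat K\"ahler metrics on a crepant resolution degenerate to a Calabi--Yau orbifold. In every dimension, and with no restriction on the singular set, the limit consists of the spectrum of the orbifold together with the spectra of its twisted sectors. On asymptotically conical resolutions, which have no massive $L^2$ eigenforms, the twisted sectors appear as long-lived states. We also prove an analogue for $\mathrm{G}_2$ manifolds and discuss the consequences for Kaluza--Klein spectra.
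\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A crepant resolution of a Calabi--Yau orbifold carries more harmonic forms than the orbifold does. The McKay correspondence accounts for the difference: each twisted sector contributes its own cohomology \cite{Batyrev,ChenRuan,DenefLoeser,DHVW,Yasuda}. In this article we show that, for the Ricci-flat metrics, the correspondence extends from the kernel of the Hodge Laplacian to its entire spectrum.

Our starting point is a puzzle in the work of Acharya, Cabrera, Corbo and Lotay \cite{ACCL}. They show that an asymptotically conical (AC) manifold has no $L^2$ eigenforms with non-zero eigenvalue \cite[Proposition 1.17]{ACCL}. Yet when a special holonomy manifold develops $ADE$ singularities along a compact submanifold, physics predicts a tower of massive modes on that submanifold. They suggest that these modes come from branes, which the Laplacian does not see \cite[Section 8.3]{ACCL}. We shall find the tower, with one copy for each generator of the Cartan subalgebra, in the Laplacian of the smooth metrics.

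\subsection{Crepant resolutions}

\begin{dfn}\label{dfn:setting}
A \emph{Calabi--Yau orbifold} $(X,\omega_0)$ is a connected complex $n$-orbifold with local groups in $\mathrm{SL}(n,\C)$ and a Ricci-flat K\"ahler metric. We assume that $X$ is either compact, or AC in the sense of \cite{ConlonHein} with compact singular set. We fix a crepant resolution $\pi:M\to X$ and an exceptional divisor $D$ such that $-D$ is $\pi$-ample. For small $t>0$ we let $\omega_t$ be the Ricci-flat K\"ahler metric in the class
\[
\pi^*[\omega_0]-t[D],
\]
and write $g_t$ and $\Delta_t$ for its Riemannian metric and Hodge Laplacian.
\end{dfn}

Every projective crepant resolution admits such a $D$, since $X$ is $\Q$-factorial. For small $t$ the class contains a K\"ahler form equal to $\omega_0$ away from the singular set. The metric $\omega_t$ is then given by Yau's theorem in the compact case. In the AC case it is given by \cite[Theorem 2.1]{ConlonHein}, and differs from $\omega_0$ at infinity by a decaying potential.

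\begin{dfn}
The \emph{inertia orbifold} of $X$ consists of the pairs $(x,(g))$, where $(g)$ is a conjugacy class in the local group at $x$. Its components $X_{(g)}$ are K\"ahler orbifolds, locally the fixed set of $g$ divided by the centraliser of $g$. One of them is $X$, and the others are the \emph{twisted sectors}. If $g$ has eigenvalues $e^{2\pi i b_j}$ with $0\leq b_j<1$, then $\age(g)=\sum b_j\in\mathbb{Z}$. We set
\begin{equation}\label{eq:orb}
\Omega^{p,q}_{\mathrm{orb}}(X)=\bigoplus_{(g)}\Omega^{p-\age(g),\,q-\age(g)}(X_{(g)}),
\end{equation}
and let $\Delta_{\mathrm{orb}}$ be the sum of the Hodge Laplacians of the $X_{(g)}$.
\end{dfn}

\subsection{Results}

Eigenvalues are always listed in increasing order, with multiplicity. Our main result is the following spectral McKay correspondence.

\begin{thm}\label{thm:main}
Suppose that $X$ is compact. For all $p,q$ and $j$, the $j$th eigenvalue of $\Delta_t$ on $\Omega^{p,q}(M)$ converges as $t\to0$ to the $j$th eigenvalue of $\Delta_{\mathrm{orb}}$ on $\Omega^{p,q}_{\mathrm{orb}}(X)$.
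\end{thm}

The singular strata may have any dimension and may meet in any way. The limit depends on neither the resolution nor $D$.

\begin{cor}\label{cor:gap}
If $X$ is compact, the first non-zero eigenvalue of $\Delta_t$ is bounded away from zero as $t\to0$, in every degree.
\end{cor}

In the AC case the twisted sectors are still compact, so they have discrete spectrum. It cannot appear as point spectrum of $\Delta_t$, but it survives in the following form.

\begin{thm}\label{thm:AC}
Suppose that $X$ is AC. Let $N$ be the multiplicity of $\lambda$ as an eigenvalue of $\Delta_{\mathrm{orb}}$ on the twisted summands of \eqref{eq:orb}. Then there are orthonormal forms $\alpha^1_t,\ldots,\alpha^N_t\in L^2\Omega^{p,q}(M,g_t)$ such that, as $t\to0$,
\begin{itemize}
\item[(a)] $\norm{(\Delta_t-\lambda)\alpha^j_t}_{L^2}\to0$;
\item[(b)] the $L^2$ norm of $\alpha^j_t$ outside any fixed neighbourhood of $D$ tends to zero.
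\end{itemize}
There are no $N+1$ orthonormal $(p,q)$-forms with these properties along any sequence $t\to0$.
\end{thm}

\begin{eg}\label{eg:conifold}
Let $X$ be the quotient of the resolved conifold $\mathcal{O}(-1)^{\oplus2}\to\mathbb{CP}^1$, with the metric of \cite{CdlO}, by a finite group $\Gamma\subseteq\mathrm{SU}(2)$ acting on the fibres. This is the example discussed in \cite[Section 8.3]{ACCL}. Each of the $r$ non-trivial conjugacy classes of $\Gamma$ gives a twisted sector of age $1$, which is a round sphere of some radius $a$. Hence Theorem \ref{thm:AC} gives $(1,1)$-forms with $\lambda=\ell(\ell+1)/a^2$ and $N=r(2\ell+1)$, for each $\ell\geq0$.
\end{eg}

The method also applies outside K\"ahler geometry. The ALE resolutions in the next statement are defined in Section \ref{sec:G2}. They include the holonomy $\mathrm{G}_2$ metrics of Joyce--Karigiannis \cite{JK}.

\begin{thm}\label{thm:G2}
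Let $(M,g_t)$ be an ALE resolution of a compact Riemannian orbifold $X$ with $ADE$ singularities along a codimension four submanifold $Z$. Let $V_Z\to Z$ be the flat bundle formed by the second cohomology of the ALE fibres. The eigenvalues on $k$-forms of $(M,g_t)$ converge to those on $\Omega^k(X)\oplus\Omega^{k-2}(Z;V_Z)$.
\end{thm}

\begin{rmk}
In Definition \ref{dfn:setting} with $X$ compact, the metrics converge to $\omega_0$ smoothly off $D$ \cite{Tosatti} and in the Gromov--Hausdorff sense \cite{RuanZhang}. Spectral convergence under Ricci bounds is known for functions \cite{CheegerColding} and for 1-forms \cite{Honda}, where no twisted sector contributes. For forms of all degrees it was recently proved under a lower bound on \emph{sectional} curvature \cite{Alexandrov,Sectional}. Theorem \ref{thm:main} shows that for Ricci-flat metrics the limit can contain infinitely many eigenvalues not coming from forms on $X$. The closest earlier works we know are \cite{AnneTakahashi}, on resolutions of isolated conical singularities, and \cite{Majewski}, on uniform elliptic theory for glued metrics on orbifold resolutions.
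\end{rmk}

\begin{rmk}
We approach the orbifold along a ray in the K\"ahler cone, so all exceptional cycles shrink at one scale. We do not treat several scales at once, and we do not obtain a rate of convergence.
\end{rmk}

\subsection{Summary}

Sections \ref{sec:dfns} and \ref{sec:top} describe the local geometry and topology of $\pi$. In Section \ref{sec:metric} we show that $g_t$ is uniformly equivalent to a model metric. No gluing construction is needed.

Section \ref{sec:weak} is the analytic core. We define weak limits of forms on $M$ as forms on the strata of $X$, and prove that wedge products pass to the limit. This is a version of the div--curl lemma \cite{Murat}. It is proved by induction on the local group, and the induction closes because crepant resolutions of quotient singularities have no odd cohomology.

Uniform equivalence of metrics would normally control eigenvalues only up to constant factors. In Section \ref{sec:conv} we recover the exact limit from the fact that the Hodge star of a K\"ahler metric is determined by wedge products with the K\"ahler form. Section \ref{sec:G2} treats $\mathrm{G}_2$ manifolds and Section \ref{sec:physics} discusses the physics.

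\section{Definitions}\label{sec:dfns}

We normalise $\ddc$ so that $\ddc\log|z|^2$ is the unit mass on $\C$. Constants are independent of $t$, and $\asymp$ denotes equivalence up to such constants. Norms are $L^2$ norms. When $t\to0$ we pass to subsequences freely.

\subsection{Local models}

Let $S$ be the singular set of $X$. Replacing $D$ by a multiple, we may assume that $M$ is the blow-up of the ideal $I=\pi_*\mathcal{O}(-D)$ and that $I$ generates $\mathcal{O}(-D)$. A \emph{chart} is a neighbourhood of $0$ in $W/G$, where $W=\C^n$ and $G\subseteq\mathrm{SU}(n)$ is finite. For a subgroup $H$ we write $W=W^H\oplus W_H$, where $W^H$ is the fixed space, and put $m_H=\dim_\C W_H$.

\begin{lem}\label{lem:ideal}
In any chart, $I$ is the ideal $I_G$ generated by some homogeneous $G$-invariant polynomials $f_j$ on $W_G$. For each isotropy group $H\subseteq G$ there is an ideal $I_H$ of the same form for $H$, equal to $I_G$ near the points with isotropy $H$.
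\end{lem}

\begin{proof}
The crepant divisors over $W/G$ correspond to the classes $(g)$ of age $1$. They are given by the monomial valuations $v_g$ whose weights are the $b_j$ \cite{ItoReid}. So $I$ is defined by inequalities $v_g(f)\geq a_g$. These are homogeneous and involve only the variables in $W_G$. Near a point with isotropy $H$, only those with $g\in H$ impose a condition.
\end{proof}

Let $Y_H\to W_H/H$ be the blow-up of $I_H$, and let $\hat Y_H=W^H\times Y_H$. Over a chart, $M$ is an open set in $\hat Y_G$. The dilations $\delta_s(z)=sz$ lift to $\hat Y_G$, which is therefore smooth. Over a conical neighbourhood of a point with isotropy $H$ we identify $\hat Y_G$ with $\hat Y_H$. A \emph{stratum} $Z\subseteq X$ is a component of the set of points with a given local group. The regular set is a stratum, with $Y_H$ a point.

Put $\chi_G=\log\sum|f_j|^2$, scaling the $f_j$ so that $\chi_G\leq0$ for $|z|\leq2$. For trivial $G$ put $\chi_G=0$. This function is plurisubharmonic and satisfies
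\begin{equation}\label{eq:chi}
|\chi_G(sz)-\chi_G(z)|\leq C|\log s|,\qquad \chi_G-\chi_H=O(1)\text{ near a point with isotropy }H.
\end{equation}
The form $\eta=\ddc\chi_G$ on $\hat Y_G\setminus D$ extends smoothly to a semipositive form in the class $-[D]$. Patching as in \cite{Demailly} gives a compactly supported function $\chi\leq0$ on $X$, smooth off $S$, with $\ddc\chi\geq-C\omega_0$ and $\chi-\chi_G$ bounded in each chart.

We also fix a function $\varrho\asymp|z|$ on $W_G/G$ which is homogeneous of degree one and, away from $0$, is a smooth function of the invariant polynomials. We write $Y_G(R)=\{\varrho\leq R\}\subseteq Y_G$.

\subsection{Model metrics}

The following metrics are rough versions of Joyce's QALE metrics \cite{Joyce}. Given a metric $h^G$ on $Y_G$, we use the same symbol for its product with the flat metric on $W^G$, and set $h^G_t=t\,\delta_{1/\sqrt t}^*h^G$.

\begin{lem}\label{lem:model}
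There are Hermitian metrics $h^G$ on the $Y_G$ with the following property. Each $p\in W$, with isotropy $H$, has a neighbourhood over which $h^G_t\asymp h^H_t$ for all small $t$, with constants independent of $p$.
\end{lem}

\begin{proof}
We use induction on $|G|$. Cover the unit sphere in $W_G$ by finitely many small balls, whose centres have isotropy groups $H_i\neq G$. On $\{\varrho\geq1\}$, patch the metrics $h^{H_i}$ with a dilation-invariant partition of unity, and extend arbitrarily over $Y_G(1)$. Over a neighbourhood of $p\notin W^G$, each $h^{H_i}_t$ which occurs is equivalent to $h^H_t$ by induction.
\end{proof}

\begin{lem}\label{lem:blowup}
Let $p_t\in W$ be bounded as $t\to0$. Along a subsequence there are a subgroup $H$ and points $q_t\in W^H$ with
\begin{equation}\label{eq:q}
|p_t-q_t|=O(\sqrt t),\qquad |gq_t-q_t|/\sqrt t\to\infty\quad\text{for }g\in G\setminus H.
\end{equation}
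For any such $q_t$, the maps $z\mapsto q_t+\sqrt t\,z$ lift to embeddings of each compact subset of $\hat Y_H$ into $\hat Y_G$ for small $t$. They pull back $t^{-1}h^G_t$ to metrics uniformly equivalent to $h^H$.
\end{lem}

\begin{proof}
Let $H$ consist of those $g$ with $|gp_t-p_t|=O(\sqrt t)$, and let $q_t$ be the $H$-average of $p_t$. The last assertion is clear if $H=G$. Otherwise, translate along $W^G$ and dilate so that $q_t$ is a unit vector in $W_G$. By \eqref{eq:q}, the rescaled value of $t$ still tends to zero. Now apply Lemma \ref{lem:model} at a limit point of $q_t$, and use induction on $|G|$.
\end{proof}

\begin{lem}\label{lem:charts}
Changes of chart, and dilations by factors in $[\frac14,4]$, are uniformly bi-Lipschitz for the metrics $h^G_t$ over compact sets.
\end{lem}

\begin{proof}
It suffices to bound the distortion along sequences. Let $\Phi$ be the map and choose $q_t$ as in Lemma \ref{lem:blowup}. The maps $\Phi_t(z)=(\Phi(q_t+\sqrt t\,z)-\Phi(q_t))/\sqrt t$ converge to a linear isomorphism. They identify $I_H$ with the corresponding ideal in the target, with generators $f'_j$ say. Hence $\Phi_t^*f'_j=\sum_k c_{jk,t}f_k$, and by the open mapping theorem the holomorphic coefficients can be chosen to converge. So the lifts of $\Phi_t$ to the blow-ups converge smoothly on compact sets, and the same holds for their inverses. Now apply Lemma \ref{lem:blowup} in both charts.
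\end{proof}

We may therefore patch the $h^G_t$ to obtain Hermitian metrics $h_t$ on $M$, with $h_t\asymp h^G_t$ in every chart and $h_t=g_0$ away from $S$.

\begin{rmk}\label{rmk:model}
Lemma \ref{lem:blowup} has three further consequences.
\begin{itemize}
\item[(a)] As $\pi$ is crepant, $\vol_{h_t}\asymp\pi^*\omega_0^n$.
\item[(b)] Smooth functions of invariant holomorphic functions are locally uniformly Lipschitz for $h_t$. By scaling, $|\d\varrho|_{h^G}\leq C$ on $\{\varrho\geq1\}$.
\item[(c)] The generator of the dilations is locally uniformly bounded for $h^G_t$. With Lemma \ref{lem:charts}, it follows that $(\{1\leq\varrho\leq4\},h^G_t)$ is uniformly bi-Lipschitz to $[1,4]\times\Sigma_t$, where $\Sigma_t=(\{\varrho=1\},h^G_t)$.
\end{itemize}
\end{rmk}

\section{Topology of the resolution}\label{sec:top}

Define
\[
V_H=\operatorname{Im}\big(H^*_c(Y_H;\C)\to H^*(Y_H;\C)\big).
\]
The intersection pairing is non-degenerate on $V_H$. Along a stratum $j_Z:Z\to X$ with group $H$, these spaces form a graded local system $V_Z$. Its monodromy acts through the finite group $\pi_0(\mathcal{N})$, where $\mathcal{N}\subseteq\mathrm{GL}(W_H)$ is the algebraic group normalising $H$ and preserving $I_H$.

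\begin{lem}\label{lem:top}
\begin{itemize}\item[]
\item[(a)] $H^{\mathrm{odd}}(Y_G)=0$, and $H^{2j}(Y_G)$ is pure of type $(j,j)$.
\item[(b)] $R\pi_*\C\cong\bigoplus_{Z,q}(j_Z)_*V^q_Z[-q]$. Likewise $H^*(Y_G)\cong\bigoplus_{(H)}V_H^{N_G(H)}$, summed over the conjugacy classes of isotropy groups.
\item[(c)] The action of $\eta$ on $V_G$ satisfies the hard Lefschetz theorem and the Hodge--Riemann relations, with middle degree $m_G$.
\item[(d)] Each class in $H^{2j}_c(Y_G)$ has a compactly supported representative whose components all have holomorphic degree at least $j$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is \cite[Theorem 8.4]{Batyrev}. By the decomposition theorem \cite{dCM,Saito}, $R\pi_*\C$ is a sum of shifted intersection complexes of local systems on the strata. The local system on $Z$ is the image of the intersection form of a transverse slice, which is $V_Z$, and it is polarised by $\eta$; see \cite[Section 2.1]{dCM} and \cite{Saito}. This gives (c). Each local branch of $\overline Z$ is the image of a vector space $W^H$ under a finite map which trivialises $V_Z$. So the intersection complex is a shift of the sheaf $(j_Z)_*V_Z$, and the stalk of this branch at $0$ is $V_H^{N_G(H)}$. Since $Y_G$ retracts onto the projective fibre $F$ over $0$, we obtain (b).

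For (d), we have $H^{2j}_c(Y_G)\cong H_{2m_G-2j}(F)$. By purity, the homology of a resolution of $F$ surjects onto this group \cite[8.2.5]{Deligne}. So by (a) the class contains a closed $(j,j)$-current supported on $F$. The inclusion of compactly supported forms into compactly supported currents is a quasi-isomorphism on each step of the Hodge filtration, which gives (d).
\end{proof}

We need the McKay correspondence in a form that includes monodromy. Let $P^{2j}_Z$ be the local system on $Z$ spanned by the conjugacy classes in $H$ which have age $j$ and fix no non-zero vector in $W_H$.

\begin{prop}\label{prop:McKay}
We have $V_Z^{2j}\cong P^{2j}_Z$ for all $Z$ and $j$.
\end{prop}

\begin{proof}
We first claim that, as a representation of $\pi_0(\mathcal{N})$, the space $H^{2j}(Y_H)$ is the permutation representation on all classes of age $j$ in $H$. Both representations are rational, and each component of $\mathcal{N}$ contains an element of finite order. By Artin's induction theorem, it suffices to compare the dimensions of the invariants of each $\gamma\in\mathcal{N}$ of finite order.

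Let $\Gamma=\langle H,\gamma\rangle$ act on $\C^*\times W_H$, acting on $\C^*$ through a faithful character of $\Gamma/H$. Then $(\C^*\times Y_H)/(\Gamma/H)$ is a crepant resolution of the quotient. By \cite[Theorem 7.5]{Batyrev}, its Hodge--Deligne polynomial is the orbifold $E$-function of the action. Cancelling the factor $uv-1$ coming from $\C^*$ gives
\[
\sum_j\dim H^{2j}_c(Y_H)^\gamma\,(uv)^j=\sum_{(g)}(uv)^{\age(g)+\dim W_H^g}=\sum_{(g)}(uv)^{m_H-\age(g^{-1})},
\]
summed over the $\Gamma$-conjugacy classes in $H$. The claim follows by Poincar\'e duality.

Now push forward to $X$ the constant sheaf on the sectors of age $j$. The result is $\bigoplus_{Z'}(j_{Z'})_*P^{2j}_{Z'}$. By the claim and Lemma \ref{lem:top}(b), it is isomorphic to $\bigoplus_{Z'}(j_{Z'})_*V^{2j}_{Z'}$ on each stratum $Z$. All these local systems have finite monodromy. By descending induction on $\dim Z$, we may cancel the terms with $Z'\neq Z$.
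\end{proof}

\section{The Ricci-flat metrics}\label{sec:metric}

Off $S$ we may write
\[
\omega_t=\omega_0+\ddc u_t,\qquad \omega_t^n=c_t\,\omega_0^n,
\]
with $u_t-t\chi$ bounded. In the compact case $c_t=1+O(t)$, and we normalise $\sup u_t=0$. In the AC case $c_t=1$ and $u_t\to0$ at infinity.

\subsection{The potentials}

\begin{lem}\label{lem:C0}
We have $t\chi-o(1)\leq u_t\leq0$, uniformly on $X$ as $t\to0$.
\end{lem}

\begin{proof}
Suppose first that $X$ is compact. We follow B{\l}ocki's argument \cite{Blocki}. The arithmetic--geometric mean inequality gives $\tr_{\omega_0}\ddc u_t\geq-Ct$, so $\norm{u_t}_{L^1}\leq Ct$ by Green's formula. For $0<\delta<t$, the function $w=u_t-(t+\delta)\chi$ tends to $+\infty$ along $S$. So it attains its minimum $-b$ at a regular point $z_0$.

Fix a small $\varepsilon>0$ and consider $w+\varepsilon|z-z_0|^2$ on a coordinate ball of fixed radius. Let $T$ be the set where it has a supporting affine function of slope at most $c\varepsilon$. On $T$ the function is at most $-b+C\varepsilon$, its real Hessian is non-negative, and its complex Hessian is at most $\omega_t$. Hence its real Hessian has bounded determinant on $T$, and $|T|\geq c\varepsilon^{2n}$ by the Alexandrov--Bakelman--Pucci argument. Thus $(b-C\varepsilon)\varepsilon^{2n}\leq C\norm{w}_{L^1}\leq Ct$. Let $\delta$, $t$ and $\varepsilon$ tend to zero in turn.

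If $X$ is AC, then $u_t$ is subharmonic, so $u_t\leq0$. Let $\rho\geq1$ be a radius function, and solve $\tr_{\omega_0}\ddc\psi=\rho^{-3}$ with $\psi=O(\rho^{-1})$ and $\nabla^2\psi=O(\rho^{-3})$. For a large constant $A$ and small $t$, the function $(t+\delta)\chi+At\psi$ is a strict subsolution of the equation for $u_t$. The maximum principle gives $u_t\geq t\chi+At\psi$.
\end{proof}

By a \emph{solution} on a ball in $W$ we mean a continuous plurisubharmonic function $v$ with
\begin{equation}\label{eq:MA}
\det(v_{i\bar j})=1.
\end{equation}
The Dirichlet problem is solvable for continuous data \cite{BedfordTaylor}, and solutions are also viscosity solutions \cite{EGZ}. We use Savin's theorem \cite{Savin} in the following form. Let $Q$ be a quadratic solution with $\frac12\leq(Q_{i\bar j})\leq2$. If $v$ is a solution on the unit ball and $\sup|v-Q|$ is less than a constant $\varepsilon_0(n)$, then $v$ is smooth, with uniform interior bounds on all derivatives of $v-Q$.

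With Lemma \ref{lem:C0}, this shows that $\omega_t\to\omega_0$ smoothly on compact subsets of $X\setminus S$.

\subsection{Uniform equivalence}

\begin{thm}\label{thm:metric}
Over each compact subset of $X$ we have $g_t\asymp h_t$.
\end{thm}

The proof compares the potential with smooth solutions on shrinking balls, in the manner of Caffarelli \cite{Caffarelli}. Savin's theorem was applied to singular K\"ahler metrics in \cite{ChiuSz}.

\begin{proof}
By Remark \ref{rmk:model}(a), it suffices to bound $\tr_{\omega_t}h_t$. Suppose that its maximum over a compact neighbourhood of $D$ is attained at $y_t$ and tends to infinity. We may assume that $\pi(y_t)\to x\in S$.

Choose a chart at $x$ in which $\omega_0=\ddc\varphi_0$, where $\varphi_0=|z|^2+O(|z|^3)$ solves \eqref{eq:MA}. This is possible since an invariant holomorphic volume form can be made constant by an equivariant change $z\mapsto\psi(z)z$. After dividing $\omega_t$ and $t$ by $c_t^{1/n}$, the potential $U$ of $\omega_t$ solves \eqref{eq:MA} off $S$. Moreover $U-t\chi_G$ is bounded, and
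\begin{equation}\label{eq:start}
\varphi_0+t\chi_G-o(1)\leq U\leq\varphi_0+o(1).
\end{equation}
Let $q_t$ and $H$ be given by Lemma \ref{lem:blowup} for the points $\pi(y_t)$.

\paragraph{Step 1: comparison.}
To a ball $B=B(c,r)$ with an isotropy group $G'$ such that $c\in W^{G'}$, we attach the function $\chi_B(z)=\chi_{G'}((z-c)/r)$. It is non-positive on $2B$. We only use balls for which $U-t\chi_B$ is bounded on $2B$.

Let $v$ be a solution on $2B$. If $U\leq v$ on the boundary, then this holds inside. The same is true of the inequality $v+t\chi_B\leq U$. Indeed, otherwise one of the functions
\[
U+\delta|z|^2-v,\qquad v+(t+\delta)\chi_B+\delta|z|^2-U
\]
has an interior maximum for some small $\delta>0$. This lies off $S$, where $U$ and $\chi_B$ are smooth, and it contradicts the viscosity inequalities for $v$.

\paragraph{Step 2: passing to a smaller ball.}
Fix a small $\varepsilon_1>0$ depending only on $n$. Call $B$ \emph{good} if there is a smooth solution $v$ on $B$ with
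\begin{equation}\label{eq:good}
v+t\chi_B\leq U\leq v,\qquad r|\nabla^3v|\leq\varepsilon_1,\qquad\tfrac12\leq(v_{i\bar j})\leq2.
\end{equation}
Suppose that $B$ is good. Let $\tilde B$ be a ball of radius $\tilde r$ such that $2\tilde B\subseteq B$ and $|\chi_{\tilde B}-\chi_B|\leq C_1$ on $2\tilde B$. Let $\tilde v$ be the solution on $2\tilde B$ with the continuous boundary values $\max(U,v-C_1t)$. Step 1 and the comparison principle give
\[
\tilde v+t\chi_{\tilde B}\leq U\leq\tilde v,\qquad v-C_1t\leq\tilde v\leq v.
\]
If $C_1t/\tilde r^2$ is small, then Savin's theorem applies to $v$ and $\tilde v$, with $Q$ the quadratic Taylor polynomial of $v$. The Schauder estimates for their difference then give
\begin{equation}\label{eq:drift}
|\nabla^2(\tilde v-v)|+\tilde r|\nabla^3(\tilde v-v)|\leq CC_1t/\tilde r^2\quad\text{on }\tilde B.
\end{equation}
Since $\tilde r\leq r/2$, the bound on third derivatives in \eqref{eq:good} is preserved.

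\paragraph{Step 3: reaching the scale $\sqrt t$.}
Let $c$ be the projection of $q_t$ to $W^G$ and fix a small $r_0$. Apply Step 2 to $\varphi_0$, using \eqref{eq:start} in place of \eqref{eq:good}. This shows that $B(c,r_0)$ is good, with complex Hessian close to the identity.

Suppose that we have reached a ball of radius $r\gg\sqrt t$ with group $G'$, centred at the projection $c$ of $q_t$ to $W^{G'}$, and that $r'=|q_t-c|=o(r)$. If $G'\neq H$, then $r'\gg\sqrt t$ by \eqref{eq:q}. Shrink concentrically to radius $4r'$, by factors in $[\frac14,\frac12]$. We may assume that $(q_t-c)/r'$ converges to a unit vector with isotropy $G''$, where $H\subseteq G''\subsetneq G'$. Pass to the ball with group $G''$ and radius $\theta r'$, centred at the projection of $q_t$ to $W^{G''}$. Here $\theta$ is small and independent of $t$.

After at most $|G|$ such stages the group is $H$ and the centre is $q_t$. We then shrink concentrically to radius $K\sqrt t$. By \eqref{eq:chi}, one constant $C_1$ serves for every step, independently of $t$ and $K$. The errors \eqref{eq:drift} sum to at most $CC_1/K^2$. So for large $K$ all of the balls are good, provided $t$ is small.

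Now rescale by $z\mapsto q_t+\sqrt t\,z$, dividing $U$ and $\omega_t$ by $t$. Subtract from $U$ the pluriharmonic part of the quadratic Taylor polynomial of $v$, averaged over $H$. Then \eqref{eq:good} and \eqref{eq:chi} give
\begin{equation}\label{eq:sandwich}
\tfrac14|z|^2+\chi_H-C\log K\leq U\leq3|z|^2\quad\text{for }|z|\leq K,
\end{equation}
where $C$ is independent of $K$.

\paragraph{Step 4: the maximum principle.}
On $\{|z|\leq K\}\subseteq\hat Y_H$ the rescaled metric is $\omega=\eta+\ddc w$, where $w=U-\chi_H$ is smooth. The points $y_t$ lie in a compact set independent of $K$. Since $\ddc w\geq-\eta$ and $w\leq3|z|^2-\chi_H$, the sub-mean value inequality gives $w(y_t)\leq C_2$, with $C_2$ independent of $K$.

Let $F$ be a small multiple of $\sum|p_i|^2$, where the $p_i$ generate the $H$-invariant polynomials on $W$, chosen so that $F\leq1$ for $|z|\leq K$. Then $\hat\omega=\eta+\ddc F$ is K\"ahler on $\hat Y_H$. The continuous function $f=\frac18|z|^2+F-w$ satisfies
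\[
\ddc f\geq\hat\omega-\omega,\qquad f(y_t)\geq-C_2,\qquad f\leq1+C\log K-\tfrac18|z|^2.
\]
Fix $K$ so large that $f\leq f(y_t)-1$ on $\{|z|=K\}$, and let $T=\tr_\omega\hat\omega$. The choice of $y_t$ and Lemma \ref{lem:blowup} give $T\leq C_3T(y_t)$ throughout. So, for $A>\log C_3$, the function $\log T+Af$ has an interior maximum.

Since $\omega$ is Ricci flat, the Chern--Lu inequality gives
\[
\tr_\omega\ddc(\log T+Af)\geq(A-C_4)T-An
\]
in the sense of distributions. If also $A>2C_4$, then $T\leq2n$ at the maximum. Hence $\log T(y_t)\leq\log2n+A(\sup f-f(y_t))$ is bounded, which is a contradiction.
\end{proof}

\section{Weak limits of forms}\label{sec:weak}

This section uses only the model metrics. Its results rest on the following estimate.

\begin{prop}\label{prop:poincare}
Let $G$ be a local group.
\begin{itemize}
\item[(a)] For $R\geq1$, every exact form $\alpha$ on $(Y_G(R),h^G)$ has a primitive of norm at most $CR\norm{\alpha}$.
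\item[(b)] Every class in the kernel of $H^*_c(Y_G)\to H^*(Y_G)$ has compactly supported representatives of arbitrarily small norm.
\end{itemize}
\end{prop}

We prove this by induction on $|G|$, together with Lemma \ref{lem:weak} and Proposition \ref{prop:divcurl}. Those two results hold over any region in $X$, or in $W_G/G$, whose local groups satisfy Proposition \ref{prop:poincare}. The proof of Proposition \ref{prop:poincare} for $G$ uses them only away from the origin of $W_G/G$, where the local groups are smaller.

\subsection{Test forms}

Take a chart centred on a stratum $Z$ with group $H$, and put $m=m_H$. For a compactly supported $q$-form $e$ on $Y_H$ we set
\[
e_t=t^{(q-m)/2}\,\delta_{1/\sqrt t}^*e,
\]
so that $\norm{e_t}_{h^H_t}=\norm{e}_{h^H}$. If $e$ is closed and $\phi$ is a smooth form on $Z$ with compact support in the chart, we call $\phi\wedge e_t$ a \emph{test form}. We write $[e]$ for the class of $e$ in $V_H$. Wedge products of $V_Z$-valued forms are taken using the intersection pairing.

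\begin{dfn}
A sequence of forms $\alpha_t$ on $M$ is \emph{admissible} if $\alpha_t$ and $\d\alpha_t$ are bounded in $L^2(h_t)$ over compact subsets of $X$. Let $\alpha=(\alpha_Z)$ consist of a $V_Z$-valued form on each stratum. We write $\alpha_t\wk\alpha$ if, for every test form,
\begin{equation}\label{eq:weak}
\int_M\alpha_t\wedge\phi\wedge e_t\to\int_Z\alpha_Z\wedge(\phi\otimes[e]).
\end{equation}
\end{dfn}

\begin{lem}\label{lem:weak}
Every admissible sequence has a subsequence with $\alpha_t\wk\alpha$, and then $\d\alpha_t\wk\d\alpha$. If $\pi_*(|\alpha_t|^2\vol_{h_t})$ converges to a measure $\mu$, then $|\alpha_Z|^2\vol_Z\leq C\mu|_Z$ over compact subsets of $X$.
\end{lem}

\begin{proof}
The fibre integrals $\int_{Y_H}\alpha_t\wedge e_t$ are bounded in $L^2$, and fibre integration commutes with $\d$. So they have weak limits compatible with $\d$. These satisfy the stated bound, since the support of $e_t$ shrinks to $Z$ and the constants in Lemma \ref{lem:model} are uniform.

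If $e=\d\sigma$ with $\sigma$ compactly supported, then $e_t=\sqrt t\,\d\sigma_t$. Integrating by parts, the limit in \eqref{eq:weak} is zero. By Proposition \ref{prop:poincare}(b), the limit therefore depends only on $[e]$.

It remains to compare two charts. The proof of Lemma \ref{lem:charts} shows that a change of chart pulls back $\phi\wedge e_t$ to $\phi\wedge(A(z)^*e)_t$, up to an error tending to zero in $L^2$. Here $A(z)$ is the normal derivative of the change of chart at $z\in Z$. The class $[A(z)^*e]$ is locally constant and gives the transition map of $V_Z$. Freezing $z$ on the sets of a fine partition of unity shows that the two limits agree.
\end{proof}

\begin{rmk}\label{rmk:capacity}
In $W^H$, the points with larger isotropy have real codimension at least two, and so have zero capacity. An identity $\d\alpha_Z=\beta_Z$ between $L^2$ forms therefore extends across them.
\end{rmk}

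\subsection{Wedge products}

\begin{prop}\label{prop:divcurl}
Let $\alpha_t\wk\alpha$ and $\beta_t\wk\beta$ be admissible. For each compactly supported continuous function $f$ on $X$,
\[
\int_Mf\,\alpha_t\wedge\beta_t\to\sum_Z\int_Zf\,\alpha_Z\wedge\beta_Z.
\]
\end{prop}

\begin{proof}
We may assume that the measures $\pi_*(\alpha_t\wedge\beta_t)$ converge to $\nu$, and that $\pi_*((|\alpha_t|^2+|\beta_t|^2)\vol_{h_t})$ converge to $\mu$. We must show that $\nu|_Z=\alpha_Z\wedge\beta_Z$ for each $Z$. On the regular stratum this is the classical div--curl lemma \cite{Murat}.

Otherwise, work on $O\times Y_H(\delta)$ with the product metric $h^H_t$, where $O$ is a small ball in $Z$. Let $f\in C^\infty_c(O)$. Choose a cut-off function $\zeta(\varrho/\delta)$, equal to $1$ for $\varrho\leq\delta/2$ and vanishing near $\varrho=\delta$. Put $a=\zeta\alpha_t$ and $b=\zeta\beta_t$. Then $\int_Zf\,\d\nu=\lim_{\delta\to0}\lim_{t\to0}\int f\,a\wedge b$. The $\mu$-measure of $\{\delta/2\leq\varrho\leq\delta\}$ tends to zero with $\delta$, so Remark \ref{rmk:model}(b) gives
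\begin{equation}\label{eq:small}
\lim_{\delta\to0}\limsup_{t\to0}\ \delta\,(\norm{\d a}+\norm{\d b})=0.
\end{equation}

Let $\Pi$ be the projection onto harmonic forms of the fibre $Y_H(\delta)$, with relative boundary conditions. By Proposition \ref{prop:poincare}(a), scaling and the Hodge star, the non-zero eigenvalues of this fibre are at least $c\delta^{-2}$. So there is a fibrewise operator $K$ with $\norm{K}\leq C\delta$ and $1-\Pi=\d K+K\d$. With the usual signs, this identity also holds on the product.

Choose closed compactly supported forms $e_j$ and $e^j$ representing dual bases of $V_H$, and define
\[
Pa=\sum_j\Big(\int_{Y_H}a\wedge e^j_t\Big)\wedge e_{j,t},\qquad
Q(a,b)=\int f\,(a\wedge b-Pa\wedge Pb).
\]
The operator $P$ is uniformly bounded and commutes with $\d$. Hence, for forms satisfying the boundary condition,
\[
|Q(a,b)|+|Q(\d a,b)\pm Q(a,\d b)|\leq C\norm{a}\norm{b}.
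\]
The intersection pairing on $H^*_c(Y_H)$ factors through $V_H$, so $Q(\Pi a,\Pi b)=0$. Substituting $a=\Pi a+\d Ka+K\d a$, and then doing the same for $b$, we obtain
\[
|Q(a,b)|\leq C\delta\,(1+\norm{\d a}+\norm{\d b}).
\]
This is negligible by \eqref{eq:small}. Finally, $Pa=P\alpha_t$ and $Pb=P\beta_t$ for small $t$. Their coefficients are forms on $O$ which are bounded in $L^2$ together with their exterior derivatives. The classical div--curl lemma on $O$ gives $\int f\,Pa\wedge Pb\to\int_Zf\,\alpha_Z\wedge\beta_Z$.
\end{proof}

\subsection{The Poincar\'e inequality}

\begin{proof}[Proof of Proposition \ref{prop:poincare}]
Write $Y=Y_G$ and $\Sigma=\{\varrho=1\}$. We assume the result for the isotropy groups $H\neq G$, and put $a_H=m_G-m_H\geq1$.

By Lemma \ref{lem:top}(a) and duality, $H^{\mathrm{odd}}_c(Y)=0$. So every even class on $\Sigma$ extends to $Y$, and $H^{\mathrm{even}}(\Sigma)\cong H^*(Y)/V_G$. Lemma \ref{lem:top}(b) then gives
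\begin{equation}\label{eq:count}
\dim H^{\mathrm{even}}(\Sigma)=\sum_{(H),\,H\neq G}\dim V_H^{N_G(H)}.
\end{equation}

\paragraph{Step 1: a spectral gap on the link.}
We regard forms on $\Sigma_t$ as forms on $\{1<\varrho<4\}$, using Remark \ref{rmk:model}(c). For each $(H)$ in \eqref{eq:count}, choose a top-degree form $\sigma_H$ of integral one, supported in a small ball of the corresponding stratum. Choose also forms $e$ of pure degree representing a basis of $V_H^{N_G(H)}$. Let $\ell_t(\alpha)$ be the vector of all the numbers $\int\alpha\wedge\sigma_H\wedge e_t$. We claim that, for small $t$ and all even forms $\alpha$ on $\Sigma_t$,
\begin{equation}\label{eq:link}
\norm{\alpha}\leq C\,(\norm{\d\alpha}+\norm{\d^*\alpha}+|\ell_t(\alpha)|).
\end{equation}

If not, there are $\alpha_t$ of norm one for which the three terms on the right tend to zero. Put $\beta_t=\d\zeta\wedge*_{\Sigma_t}\bar\alpha_t$, where $\zeta(\varrho)$ increases from $0$ to $1$ inside the annulus. Both sequences are admissible, their limits $\alpha$ and $\beta$ are closed, and $|\int\alpha_t\wedge\beta_t|=1$.

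By Remark \ref{rmk:capacity}, the component $\alpha_H$ lifts to a closed $V_H$-valued form on an annulus in $\C^{a_H}$. It has even form degree, since $V_H$ is even. The annulus retracts to an odd-dimensional sphere, so the parts of positive degree are exact. The part of degree zero is a constant in $V_H^{N_G(H)}$, and it vanishes because $\ell_t(\alpha_t)\to0$. As $\beta_H$ is closed with compact support, $\int\alpha_H\wedge\beta_H=0$ for every $H$. This contradicts Proposition \ref{prop:divcurl} and proves \eqref{eq:link}.

By \eqref{eq:link}, there is $c>0$ such that $\ell_t$ is injective on the span of the even eigenforms with eigenvalue below $c$. By \eqref{eq:count}, these eigenforms must all be harmonic. Every non-zero eigenvalue occurs in two consecutive degrees, so $\Sigma_t$ has a uniform spectral gap in all degrees.

\paragraph{Step 2: annuli.}
We now use the metric $h^G$. Rescale Step 1 with $t=r^{-2}$, where $r\geq r_0$ and $r_0$ is large. By the K\"unneth formula, each exact form $\alpha$ on $\{r\leq\varrho\leq4r\}$ or on $\{2r\leq\varrho\leq4r\}$ has a primitive of norm at most $Cr\norm{\alpha}$.

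For $x\in H^*(\Sigma)$, let $|x|_r$ be the least norm of a representative on the first of these annuli. The second gives an equivalent norm. If $\alpha$ is harmonic with even class $x$, then $\norm{\alpha}\asymp|\ell_t(\alpha)|$ by \eqref{eq:link}. The entries of $\ell_t(\alpha)$ are $t^{(\deg e-m_H)/2}\langle x,e\rangle$, where the period $\langle x,e\rangle$ over a transverse slice does not depend on $t$. It involves only the part of $x$ of degree $k=2m_H-\deg e$, and rescaling multiplies norms of $k$-forms by $r^{m_G-k}$. We obtain $|x|_r\asymp\sum r^{a_H}|\langle x,e\rangle|$, and hence
\begin{equation}\label{eq:growth}
|x|_r\leq C\,\frac rR\,|x|_R\qquad\text{for }x\text{ even and }r_0\leq r\leq R.
\end{equation}
For odd classes $b$, Poincar\'e duality on $\Sigma$ gives
\begin{equation}\label{eq:dual}
|b|_r\asymp r\sup_{x\neq0}\frac{|\langle b,x\rangle|}{|x|_r}.
\end{equation}

A class as in (b) is represented by $\d\zeta(\varrho/r)\wedge b$ for some odd class $b$ and any $r$. By \eqref{eq:growth} and \eqref{eq:dual}, this representative can be chosen with norm $O(r^{-1})$. This proves (b).

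\paragraph{Step 3: gluing.}
We use a Mayer--Vietoris argument with estimates, as in \cite{McGowan}. Put $r_j=2^jr_0$, $U_0=Y(4r_0)$ and $U_j=\{r_j\leq\varrho\leq4r_j\}$ for $j\geq1$. By Lemma \ref{lem:charts}, it suffices to prove (a) for $R=4r_J$.

Suppose that $\gamma_0,\ldots,\gamma_J$ are forms on the $U_j$ with $\gamma_j-\gamma_{j+1}=\d\sigma_j$ on the overlaps. Choose $\sigma_j$ as in Step 2, and cut-off functions $\zeta_j$ with $|\d\zeta_j|\leq C/r_j$. The forms $\gamma_j-\d(\zeta_j\sigma_j)$ join together to give a form $\gamma$ on $Y(R)$. It differs from each $\gamma_j$ by an exact form, and
\begin{equation}\label{eq:glue}
\norm{\gamma}^2\leq C\sum_j\norm{\gamma_j}^2.
\end{equation}

Apply this to the least representatives of an even class $x$ on the annuli, and to a fixed linear choice of extension on $U_0$. By \eqref{eq:growth}, for each $j$ the class $x$ has a closed extension $\tilde x$ to $Y(4r_j)$ with
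\begin{equation}\label{eq:extend}
\norm{\tilde x}\leq C|x|_{r_j}.
\end{equation}

\paragraph{Step 4: conclusion.}
Let $\alpha=\d\gamma$ on $Y(R)$. Choose primitives $\gamma_j$ on the $U_j$ with $\norm{\gamma_j}\leq Cr_j\norm{\alpha}$. We correct them so that Step 3 applies.

If $\alpha$ is odd, the classes $x_j=[\gamma_j-\gamma_{j+1}]$ are even, and $|x_j|_{r_j}\leq Cr_j\norm{\alpha}$. Replace $\gamma_j$ by $\gamma_j-\sum_{i\geq j}\tilde x_i$. The differences are now exact, and $\sum_i\norm{\tilde x_i}\leq CR\norm{\alpha}$ by \eqref{eq:extend}.

If $\alpha$ is even, the classes $b_j=[\gamma-\gamma_j]$ on $U_j$ are odd, and $b_0=0$. Let $\zeta$ be a cut-off function which falls from $1$ to $0$ across $U_j$. For an even class $x$, Stokes' theorem and \eqref{eq:extend} give
\[
|\langle b_j,x\rangle|=\Big|\int\zeta\,\alpha\wedge\tilde x+\int\d\zeta\wedge\gamma_j\wedge\tilde x\Big|\leq C\norm{\alpha}\,|x|_{r_j}.
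\]
So $|b_j|_{r_j}\leq Cr_j\norm{\alpha}$ by \eqref{eq:dual}. Adding the least representative of $b_j$ to $\gamma_j$ makes the differences exact.

In both cases, \eqref{eq:glue} yields a primitive of norm at most $CR\norm{\alpha}$.
\end{proof}

\section{Convergence of eigenforms}\label{sec:conv}

By Theorem \ref{thm:metric}, the results of Section \ref{sec:weak} apply to $g_t$, which we use for all norms from now on.

\subsection{The limiting operator}

Let $\mathcal{H}=\bigoplus_ZL^2\Omega^*(Z;V_Z)$. We give $V^{2j}_Z$ the type $(j,j)$, and let $L$ be the product with $\omega_0|_Z+\eta$. Recall Weil's formula on a K\"ahler $n$-fold: if $\alpha$ is primitive of type $(p,q)$, then
\begin{equation}\label{eq:Weil}
*L^j\alpha=c(n,j,p,q)\,L^{n-p-q-j}\alpha.
\end{equation}

By Lemma \ref{lem:top}(c), each fibre $\Lambda^*T^*Z\otimes V_Z$ is a tensor product of two spaces satisfying hard Lefschetz and the Hodge--Riemann relations. So \eqref{eq:Weil} defines an operator $*$ on $\mathcal{H}$. The inner product $\sum_Z\int_Z\alpha_Z\wedge*\bar\beta_Z$ is the $L^2$ product formed from $\omega_0|_Z$ and the Hodge--Riemann metric on $V_Z$. The latter is flat, since monodromy preserves $\eta$ and the intersection pairing.

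Isomorphic unitary local systems are unitarily isomorphic. So Proposition \ref{prop:McKay} identifies $\mathcal{H}$ with the $L^2$ completion of $\Omega^{*,*}_{\mathrm{orb}}(X)$, preserving the bigrading, $\d$ and $\d^*=-*\d*$. By Remark \ref{rmk:capacity}, identities involving these operators and $L^2$ forms hold on the whole of each sector.

\subsection{The Hodge star}

We say that $\alpha_t$ has \emph{bounded energy} if $\norm{\alpha_t}+\norm{\d\alpha_t}+\norm{\d^*\alpha_t}$ is bounded.

\begin{prop}\label{prop:star}
If $\alpha_t$ has bounded energy and $\alpha_t\wk\alpha$, then $*\alpha_t\wk*\alpha$. If $\alpha_t$ has type $(p,q)$, then so does $\alpha$.
\end{prop}

\begin{proof}
Test $\alpha_t$ against forms $\phi\wedge e_t$, with $\phi$ of pure type and $e$ as in Lemma \ref{lem:top}(d). If $\alpha_t$ has type $(p,q)$, this shows that all components of $\alpha$ have holomorphic degree at least $p$. The conjugate argument shows that $\alpha$ has type $(p,q)$.

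We next show that $\omega_t\wedge\alpha_t\wk L\alpha$ for every admissible sequence. By Proposition \ref{prop:divcurl}, it suffices to prove that $\omega_t\wedge\phi\wedge e_t\wk L(\phi\otimes[e])$ for test forms. The support of this sequence shrinks to a compact subset of $Z$, so we need only evaluate
\[
\int\omega_t\wedge\phi\wedge\phi'\wedge e_t\wedge e'_t
\]
for $e$ and $e'$ of even degree. It vanishes unless $\deg e+\deg e'$ is $2m_H-2$ or $2m_H$.

In the first case only the restriction of $\omega_t$ to the fibres contributes, and its class is $t[\eta]$. The factor $t$ cancels the normalisation of $e_t\wedge e'_t$. The integral is therefore exactly $\int\phi\wedge\phi'\cdot\int\eta\wedge e\wedge e'$.

In the second case only the restrictions of $\omega_t$ to the slices $W^H\times\{\delta_{\sqrt t}\,y\}$ contribute. They are bounded by Theorem \ref{thm:metric}. For $y\notin D$, Lemma \ref{lem:C0} and \eqref{eq:chi} show that $u_t\to0$ uniformly on these slices. So the restrictions converge weakly to $\omega_0|_Z$. By dominated convergence, the limit is $\int\omega_0\wedge\phi\wedge\phi'\cdot\int e\wedge e'$. This proves the assertion about $L$.

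The type and Lefschetz decompositions commute with $\Delta_t$. So $\alpha_t$ is a sum of terms $\omega_t^j\wedge\beta_t$, where $\beta_t$ is primitive, has pure type and has bounded energy. By the above, the limit of $\beta_t$ is primitive of the same type. Hence \eqref{eq:Weil} passes to the limit.
\end{proof}

Call a sequence \emph{tight} if no $L^2$ mass escapes to infinity in $X$; this is automatic when $X$ is compact. Propositions \ref{prop:divcurl} and \ref{prop:star} show that, for sequences $\alpha_t\wk\alpha$ and $\beta_t\wk\beta$ of bounded energy,
\begin{equation}\label{eq:inner}
\int_Mf\,\langle\alpha_t,\beta_t\rangle\vol_{g_t}\to\sum_Z\int_Zf\,\langle\alpha_Z,\beta_Z\rangle\vol_Z .
\end{equation}
Here $f$ is continuous with compact support. If the sequences are tight we may also take $f=1$.

\subsection{The spectrum}

Write $R_t=(\Delta_t+1)^{-1}$ and $R=(\Delta_{\mathrm{orb}}+1)^{-1}$.

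\begin{lem}\label{lem:resolvent}
Suppose that $\beta_t\wk\beta$ is tight and that $\norm{\beta_t}+\norm{\d\beta_t}$ is bounded. Then $R_t\beta_t$ is tight, has bounded energy, and satisfies $R_t\beta_t\wk R\beta$.
\end{lem}

\begin{proof}
Put $\alpha_t=R_t\beta_t$. Since $\d\alpha_t=R_t\d\beta_t$, the sequences $\alpha_t$, $\d\alpha_t$, $\d^*\alpha_t$ and $\d^*\d\alpha_t$ all have bounded energy. By Lemma \ref{lem:weak} and Proposition \ref{prop:star}, any weak limit $\alpha$ lies in $\mathcal{H}$ and solves $(\Delta_{\mathrm{orb}}+1)\alpha=\beta$. The sectors are complete, so $\alpha=R\beta$.

For tightness, let $\zeta$ be a cut-off function which rises from $0$ to $1$ between radii $\rho$ and $2\rho$. Integration by parts gives $\norm{\zeta\alpha_t}^2\leq\norm{\zeta\beta_t}\norm{\zeta\alpha_t}+\sup|\d\zeta|^2\norm{\alpha_t}^2$. For small $t$ we have $|\d\zeta|\leq C/\rho$, which gives the result.
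\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:AC}]
We first show that approximate eigenforms converge to eigenforms. Let $\alpha_t$ be a tight sequence of unit $(p,q)$-forms with $\norm{(\Delta_t-\lambda)\alpha_t}\to0$. It has bounded energy, so we may assume that $\alpha_t\wk\alpha$. Since $\norm{\alpha_t-(1+\lambda)R_t\alpha_t}\to0$, Lemma \ref{lem:resolvent} gives $\alpha=(1+\lambda)R\alpha$. Thus $\alpha$ is a $\lambda$-eigenform of type $(p,q)$. By \eqref{eq:inner}, orthonormal families have orthonormal limits.

In the compact case, this shows that the lower limit of the $j$th eigenvalue of $\Delta_t$ is at least the $j$th eigenvalue of $\Delta_{\mathrm{orb}}$. In the AC case, condition (b) implies tightness and forces $\alpha$ to vanish on the regular stratum. This proves the last assertion of Theorem \ref{thm:AC}.

Conversely, let $\alpha\in\mathcal{H}$ be a $\lambda$-eigenform of type $(p,q)$ and let $\varepsilon>0$. We have $\phi\wedge e_t\wk\phi\otimes[e]$, and these limits span a dense subspace of $\mathcal{H}$. So there is a finite sum of test forms $\psi_t\wk\psi$ with $\norm{\psi-(1+\lambda)^2\alpha}<\varepsilon$. By Lemma \ref{lem:resolvent}, the sequences
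\[
\alpha_t=R_t^2\psi_t\qquad\text{and}\qquad(\Delta_t-\lambda)\alpha_t=R_t\psi_t-(1+\lambda)\alpha_t
\]
are tight and have bounded energy. Their limits lie within $(1+\lambda)\varepsilon$ of $\alpha$ and $0$ respectively. This remains true after projecting $\alpha_t$ to type $(p,q)$.

Apply this to a finite orthonormal family of eigenforms, use \eqref{eq:inner}, and let $\varepsilon\to0$ slowly with $t$. We obtain $(p,q)$-forms whose Gram matrix tends to the identity and which satisfy $\norm{(\Delta_t-\lambda)\alpha_t}\to0$, each for its own $\lambda$. In the compact case, the min-max principle gives the remaining inequality in Theorem \ref{thm:main}. In the AC case, if the eigenforms lie in the twisted sectors, then \eqref{eq:inner} gives condition (b). Orthonormalising completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
By Lemma \ref{lem:top}(b) and Proposition \ref{prop:McKay}, the kernels of $\Delta_t$ and $\Delta_{\mathrm{orb}}$ have the same dimension in each degree. Now apply Theorem \ref{thm:main}.
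\end{proof}

\section{Eigenforms and holonomy \texorpdfstring{G\textsubscript{2}}{G2}}\label{sec:G2}

Let $(X,g_0)$ be a compact oriented Riemannian orbifold. Suppose that its singular set is a submanifold $Z$ with normal cones $\C^2/\Gamma$, where $\Gamma\subseteq\mathrm{SU}(2)$. Let $\pi:M\to X$ replace the normal cones by their minimal resolutions $Y_\Gamma$. We assume that the transition maps act on the fibres by lifts of linear or antilinear isometries.

\begin{dfn}
Metrics $g_t$ on $M$ form an \emph{ALE resolution} if the following hold.
\begin{itemize}
\item $g_t\to g_0$ uniformly on compact subsets of $X\setminus Z$.
\item For each $z\in Z$ there is an ALE hyperk\"ahler metric $h$ on $Y_\Gamma$, compatible with the complex orientation and asymptotic to the normal cone, with this property. For each $\varepsilon>0$, over some neighbourhood of $z$ and for all small $t$, the metric $g_t$ is within a factor $1+\varepsilon$ of $g_Z\oplus t\,\delta_{1/\sqrt t}^*h$ in a local trivialisation.
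\end{itemize}
\end{dfn}

\begin{eg}
The glued metrics of \cite{JK} have this form, with their parameter equal to $\sqrt t$. So do those of Joyce's Kummer construction \cite{Joyce}, when the singular set is a disjoint union of $3$-manifolds with normal cone $\C^2/\{\pm1\}$. Passing to the torsion-free $\mathrm{G}_2$-structure changes the metric by $o(1)$ in $C^0$ \cite[Theorem 11.6.1]{Joyce}. Hence the holonomy $\mathrm{G}_2$ metrics are ALE resolutions.
\end{eg}

\begin{proof}[Proof of Theorem \ref{thm:G2}]
We have $h\asymp h^\Gamma$. Lemma \ref{lem:weak} and Proposition \ref{prop:divcurl} make no use of a complex structure along $Z$, so they apply here. Give $V_Z=H^2(Y_\Gamma)$ the flat metric which is minus the intersection form, and define $*(\phi\otimes v)=-(*\phi)\otimes v$. It suffices to prove that $*$ passes to weak limits for sequences of bounded energy. The rest of Section \ref{sec:conv} then applies, with degrees in place of types.

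On the regular stratum this follows from the convergence of the metrics. Fix $z\in Z$, $v\in V_Z$ and $\varepsilon>0$. The $L^2$ harmonic form on $(Y_\Gamma,h)$ representing $v$ is an $L^2$ limit of compactly supported representatives. It is anti-self-dual, since the coefficients of its self-dual part in the hyperk\"ahler frame are $L^2$ harmonic functions. So we may choose $e$ with $[e]=v$, $\norm{e}\leq2|v|$ and $\norm{e+*e}\leq\varepsilon|v|$. For $\phi$ supported near $z$ and small $t$, we then have
\[
\norm{*(\phi\wedge e_t)+(*\phi)\wedge e_t}\leq C\varepsilon\norm{\phi}\,|v|.
\]
Suppose that $\alpha_t\wk\alpha$ and $*\alpha_t\wk\beta$, and let $\mu$ be as in Lemma \ref{lem:weak}. Testing against $\phi\wedge e_t$ shows that $|\beta_Z-*\alpha_Z|^2\vol_Z\leq C\varepsilon^2\mu|_Z$ near $z$. Since $z$ and $\varepsilon$ are arbitrary, $\beta_Z=*\alpha_Z$.
\end{proof}

\section{Physical interpretation}\label{sec:physics}

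Nothing in this section is used in the proofs.

\subsection{Compact spaces}

Eigenvalues of the Hodge Laplacian give the squared masses of Kaluza--Klein modes of the form fields. Near an $ADE$ singularity along $Z$, M-theory is expected to reduce to seven-dimensional super Yang--Mills theory, compactified on $Z$. Resolving the singularity breaks the gauge group to a maximal torus. The modes of the abelian fields should then be the eigenforms on $Z$ with values in the bundle of Cartan subalgebras, which is $V_Z$.

Theorems \ref{thm:main} and \ref{thm:G2} confirm this spectrum, and show that the Hodge Laplacian has no other modes of bounded mass apart from those of the orbifold. Theorem \ref{thm:main} also gives the answer where singular strata meet or have higher codimension. Wrapped branes are needed for the charged states, but not for these towers.

\subsection{Asymptotically conical spaces}

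For $t>0$ and $\lambda>0$, none of the forms in Theorem \ref{thm:AC} is an exact eigenform, by \cite[Proposition 1.17]{ACCL}. However, condition (a) gives
\[
\norm{e^{-is\Delta_t}\alpha^j_t-e^{-is\lambda}\alpha^j_t}\leq|s|\,o(1)\quad\text{as }t\to0.
\]
So each mode stays near the exceptional set for a time which tends to infinity as the resolution shrinks. In Example \ref{eg:conifold}, the predicted Kaluza--Klein particles on $\mathbb{CP}^1$ are therefore present as metastable states, with the expected masses and multiplicities. It would be interesting to compute their decay rates.

\begin{thebibliography}{99}
\small

\bibitem{ACCL} B.~S.~Acharya, L.~M.~Cabrera, S.~Corbo and J.~D.~Lotay, \emph{Eigenforms and special holonomy}, arXiv:2608.09878.

\bibitem{AnneTakahashi} C.~Ann\'e and J.~Takahashi, \emph{Partial collapsing and the spectrum of the Hodge--de Rham operator}, Anal. PDE 8 (2015).

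\bibitem{Batyrev} V.~V.~Batyrev, \emph{Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs}, J. Eur. Math. Soc. 1 (1999), 5--33.

\bibitem{BedfordTaylor} E.~Bedford and B.~A.~Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976).

\bibitem{Blocki} Z.~B{\l}ocki, \emph{On uniform estimate in Calabi--Yau theorem}, Sci. China Ser. A 48 (2005).

\bibitem{Caffarelli} L.~A.~Caffarelli, \emph{Interior a priori estimates for solutions of fully non-linear equations}, Ann. of Math. 130 (1989).

\bibitem{CdlO} P.~Candelas and X.~de la Ossa, \emph{Comments on conifolds}, Nuclear Phys. B 342 (1990).

\bibitem{dCM} M.~A.~de Cataldo and L.~Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem{CheegerColding} J.~Cheeger and T.~H.~Colding, \emph{On the structure of spaces with Ricci curvature bounded below III}, J. Differential Geom. 54 (2000).

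\bibitem{ChenRuan} W.~Chen and Y.~Ruan, \emph{A new cohomology theory of orbifold}, Comm. Math. Phys. 248 (2004).

\bibitem{ChiuSz} S.-K.~Chiu and G.~Sz\'ekelyhidi, \emph{Higher regularity for singular K\"ahler metrics}, Duke Math. J. 172 (2023).

\bibitem{ConlonHein} R.~J.~Conlon and H.-J.~Hein, \emph{Asymptotically conical Calabi--Yau manifolds, I}, Duke Math. J. 162 (2013).

\bibitem{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem{Demailly} J.-P.~Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem{DenefLoeser} J.~Denef and F.~Loeser, \emph{Motivic integration, quotient singularities and the McKay correspondence}, Compositio Math. 131 (2002).

\bibitem{DHVW} L.~Dixon, J.~Harvey, C.~Vafa and E.~Witten, \emph{Strings on orbifolds}, Nuclear Phys. B 261 (1985).

\bibitem{EGZ} P.~Eyssidieux, V.~Guedj and A.~Zeriahi, \emph{Viscosity solutions to degenerate complex Monge--Amp\`ere equations}, Comm. Pure Appl. Math. 64 (2011).

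\bibitem{Honda} S.~Honda, \emph{Spectral convergence under bounded Ricci curvature}, J. Funct. Anal. 273 (2017).

\bibitem{ItoReid} Y.~Ito and M.~Reid, \emph{The McKay correspondence for finite subgroups of $\mathrm{SL}(3,\C)$}, in Higher-dimensional complex varieties, de Gruyter, 1996.

\bibitem{Joyce} D.~D.~Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem{JK} D.~Joyce and S.~Karigiannis, \emph{A new construction of compact torsion-free $\mathrm{G}_2$-manifolds by gluing families of Eguchi--Hanson spaces}, J. Differential Geom. 117 (2021).

\bibitem{Majewski} V.~F.~Majewski, \emph{Dirac operators on orbifold resolutions: uniform elliptic theory}, arXiv:2503.08395.

\bibitem{McGowan} J.~McGowan, \emph{The $p$-spectrum of the Laplacian on compact hyperbolic three manifolds}, Math. Ann. 297 (1993).

\bibitem{Murat} F.~Murat, \emph{Compacit\'e par compensation}, Ann. Scuola Norm. Sup. Pisa 5 (1978).

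\bibitem{RuanZhang} W.-D.~Ruan and Y.~Zhang, \emph{Convergence of Calabi--Yau manifolds}, Adv. Math. 228 (2011).

\bibitem{Saito} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988); \emph{Decomposition theorem for proper K\"ahler morphisms}, Tohoku Math. J. 42 (1990).

\bibitem{Savin} O.~Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem{Tosatti} V.~Tosatti, \emph{Limits of Calabi--Yau metrics when the K\"ahler class degenerates}, J. Eur. Math. Soc. 11 (2009).

\bibitem{Yasuda} T.~Yasuda, \emph{Twisted jets, motivic measures and orbifold cohomology}, Compositio Math. 140 (2004).

\bibitem{Alexandrov} \emph{Compactness and bi-Lipschitz stability of Alexandrov spaces}, preprint, arXiv:2612.29362.

\bibitem{Sectional} \emph{Spectral convergence under a uniform lower sectional curvature bound}, preprint, arXiv:2612.31032.

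\end{thebibliography}

\end{document}
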